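\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}

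\begin{document}
\title{Finsler metrics of positive flag curvature on products of compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth Finsler metrics of positive flag curvature on the compact simply connected symmetric spaces $G/K$ with $\rk G-\rk K\leq 1$, subject to a restriction on three types of irreducible factors. There is no bound on the number of factors, on their ranks or on their dimensions. For example, every product of even dimensional spheres carries such a metric, and so does its product with one odd dimensional sphere of dimension at least three.
\end{abstract}

\section{Introduction}

The search for closed manifolds of positive curvature has traditionally started from coset spaces. Those with an invariant Riemannian metric of positive sectional curvature form a short list, due to Berger, Wallach, Aloff--Wallach and B\'erard-Bergery; see \cite{WZ}. A first necessary condition on $G/K$ is the rank condition $\rk G-\rk K\leq1$, but very few of the spaces satisfying it are on the list.

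One may hope that Finsler metrics give more examples. As long as the metric is invariant, the known classifications point the other way. The rank condition remains necessary, and in even dimensions the list is the Riemannian one \cite{XDHH}. For reversible metrics in odd dimensions, M. Xu and S. Deng \cite{XD} and then M. Xu and W. Ziller \cite{XZ} showed that at most five spaces can be added. In particular, a symmetric space $G/K$ of rank at least two has no $G$-invariant Finsler metric of positive flag curvature. This leaves the question about the manifolds themselves.

\begin{problem}\label{problem}
Which compact simply connected coset spaces carry a Finsler metric of positive flag curvature, when no invariance is required?
\end{problem}

The Riemannian version of this problem has recently seen a breakthrough. S. Brendle and P.-K. Hung \cite{BH} constructed a positively curved metric on $S^2\times S^2$. Later preprints treat, among others, $S^2\times S^3$ and $S^3\times S^3$ \cite{GFL}, $S^n\times S^n$ for $n\leq7$ \cite{LP}, $S^{15}\times S^{15}$ \cite{S15} and $S^2\times S^3\times S^2$ \cite{S232}. These constructions concern particular spaces of small rank and dimension.

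In this paper we study Problem \ref{problem} for symmetric spaces with arbitrarily many factors. Let $M=G/K$ be a compact simply connected symmetric space, and call $c(M)=\rk G-\rk K$ its {\it corank}. Denote by $e(M)$ the number of irreducible factors of $M$ which belong to the list
\begin{equation}\label{list}
\mathrm{SU}(3)/\mathrm{SO}(3),\quad \mathrm{F}_4/\mathrm{Sp}(3)\mathrm{Sp}(1),\quad
\mathrm{SO}(2k+1)/\mathrm{SO}(p)\mathrm{SO}(2k+1-p),\ \ 3\leq p\leq k .
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a compact simply connected symmetric space with $c(M)+e(M)\leq1$. Then $M$ admits a smooth, strongly convex Finsler metric of positive flag curvature.
\end{theorem}

So, in the absence of the factors (\ref{list}), the rank condition which is necessary for an invariant metric is sufficient for a non-invariant one. Since $c$ and $e$ are additive under products, we obtain

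\begin{corollary}
The following manifolds admit Finsler metrics of positive flag curvature:
\begin{description}
\item{\rm (1)} every product of even dimensional spheres, compact simply connected Hermitian symmetric spaces, quaternionic Grassmannians, real Grassmannians $\mathrm{SO}(2p+2q)/\mathrm{SO}(2p)\mathrm{SO}(2q)$, and simply connected exceptional symmetric spaces of corank zero other than $\mathrm{F}_4/\mathrm{Sp}(3)\mathrm{Sp}(1)$;
\item{\rm (2)} the odd dimensional spaces $\mathrm{SO}(2p+2q+2)/\mathrm{SO}(2p+1)\mathrm{SO}(2q+1)$ with $p+q\geq1$, which include the spheres $S^{2p+1}$, and the product of any one of them with a manifold from (1).
\end{description}
\end{corollary}

For instance, $(S^2)^k$ and $(S^2)^{k-1}\times S^3$ give examples with total Betti number $2^{[n/2]}$ in each dimension $n\geq2$. Simple connectivity cannot be omitted from Theorem \ref{main}, because Synge's theorem \cite{BCS} excludes $\R\mathrm{P}^2\times\R\mathrm{P}^2$. The theorem does not settle Problem \ref{problem} for all symmetric spaces, and we do not obtain reversible metrics. Subsection \ref{remarks} indicates where the hypothesis is needed.

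The construction is guided by complex geometry. L. Lempert and R. Sz\H{o}ke \cite{LS} showed that a Riemannian metric is nonnegatively curved if its adapted complex structure is defined on the whole tangent bundle; for adapted structures of Finsler metrics see \cite{DK}. C. LeBrun and L. Mason \cite{LM} produced Zoll structures by moving a totally real submanifold and following the holomorphic discs attached to it. In this spirit we move $M$ inside its complexification along $i\varphi$, where $\varphi$ is a vector field. We only do so formally, to second order, and no result of these papers is used. In higher rank there are resonances, which we remove by first changing the norm. The second order term of the curvature is then nonnegative, and it is positive when $\varphi$ has suitable Fourier coefficients along every geodesic. To find such a field, we destroy most closed geodesics by the Killing deformation of A. Katok \cite{Ka}; see also \cite{FM}.

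Section 2 collects the curvature formula and the notation. Section 3 reduces Theorem \ref{main} to two statements and defines the metrics. Their flag curvature is estimated in Section 4. The field $\varphi$ is constructed in Sections 5 and 6.

\section{Preliminaries}

We refer to \cite{BCS} for Finsler geometry, and to \cite{He,Kn} for symmetric spaces and root systems.

\subsection{Hamiltonians and flag curvature}

Let $H$ be a smooth positive function on $T^*M\backslash0$ which is positively homogeneous of degree one. Denote the Liouville form by $\vartheta_0$, the radial vector field by $\mathbf r$, and the vertical distribution by $V$. The Hamiltonian flow of $H$ acts on the symplectic vector bundle $\ker\vartheta_0/\R\mathbf r$. Along an orbit, choose linear Darboux coordinates $(x,y)$ on this bundle such that $V/\R\mathbf r=\{x=0\}$. The linearized flow has the form
\begin{equation}\label{linear}
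x'=Ay+Bx,\qquad y'=-Cx-B^{T}y,
\end{equation}
where $A$ and $C$ are symmetric and $A$ is the fibre Hessian of $H$. Thus $H$ is the dual of a Finsler metric exactly when $A>0$ along all orbits. In that case the orbits project to unit speed geodesics, the functions $x(t)$ represent the normal Jacobi fields, and $A^{-1}$ represents a constant multiple of the fundamental tensor.

The next lemma is a form of the well known description of curvature as a matrix Schwarzian derivative; see \cite{AD,DV}. For a symmetric matrix $P(t)$ put $\cD P=P'-BP-PB^T$.

\begin{lemma}\label{curv}
The function $H$ is the dual of a Finsler metric of positive flag curvature if and only if $A$ and
\begin{equation}\label{Q}
Q=ACA+\tfrac12\cD^2A-\tfrac34(\cD A)A^{-1}(\cD A)
\end{equation}
are positive definite along all orbits.
\end{lemma}

\begin{proof}
A substitution $x=P\hat x$, $y=(P^T)^{-1}\hat y$ with $P'=BP$ changes $Q$ by a congruence and makes $B=0$. Now write $A=UU^T$ with $Z=U^{-1}U'$ symmetric, by solving $U'=\frac12A'A^{-1}U$. Then $A'=2UZU^T$ and $A''=U(4Z^2+2Z')U^T$. The components $q=U^{-1}x$ of a Jacobi field in this orthonormal frame satisfy
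$$q''+(U^TCU+Z'-Z^2)q=0 .$$
There is no first order term, so the frame is parallel, and the coefficient of $q$ is the Riemann curvature. It equals $U^{-1}Q(U^T)^{-1}$.
\end{proof}

\subsection{The cotangent bundle of a symmetric space}

Write $M=G/K$, where $G$ is compact and simply connected and $K$ is the (connected) fixed group of an involution $\theta$. Let $\fg=\fk+\fm$ be the Cartan decomposition, with the negative of the Killing form as inner product. Then $T^*M=G\times_K\fm$. Functions on $T^*M$ are $K$-invariant functions $F(g,\mu)$, and vector fields on $M$ are maps $\varphi:G\to\fm$ with $\varphi(gk)=\Ad_k^{-1}\varphi(g)$. We write $R_X$ for the derivative along $g\exp(sX)$, extended complex linearly in $X$, and $\partial_\eta$ for the derivative in $\mu$ in the direction $\eta$. A pair $(x,y)\in\fm\oplus\fm$ stands for the velocity of $[g\exp(sx),\mu+sy]$ at $s=0$. These are linear Darboux coordinates.

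Let $\Phi$ be a $K$-invariant convex function on $\fm$, positively homogeneous of degree one and $C^1$ away from $0$. Put $\nu=\nabla\Phi(\mu)$. By invariance, $\nu$ lies in each maximal abelian subspace $\fa\subset\fm$ containing $\mu$, and a restricted root vanishing on $\mu$ vanishes on $\nu$. If $\Phi$ is smooth and $W\in\fg$, the Hamiltonian
\begin{equation}\label{H}
H(g,\mu)=\Phi(\mu)+\langle\Ad_g\mu,W\rangle
\end{equation}
has the flow
\begin{equation}\label{flow}
\Gamma_t[g,\mu]=[g(t),\mu],\qquad g(t)=\exp(tW)\,g\exp(t\nu).
\end{equation}
Define the operators $A=\mathrm{Hess}\,\Phi(\mu)$, $\rho=(-\ad_\mu^2)^{1/2}$, $\omega=(-\ad_\nu^2)^{1/2}$ and $C=-\ad_\mu\ad_\nu$ on $\fm$. We have $A[\zeta,\mu]=[\zeta,\nu]$ for $\zeta\in\fk$. So $A$ acts as $\alpha(\nu)/\alpha(\mu)\geq0$ on a restricted root space with $\alpha(\mu)\neq0$. It follows that the four operators commute, and
$$\omega=A\rho,\qquad C=\rho\,\omega,\qquad AC=\omega^2 .$$
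For a variation $(x_0,y_0)$ of the initial point, $\zeta=g(t)^{-1}\delta g(t)$ satisfies $\zeta'=-[\nu,\zeta]+Ay_0$, and the coordinates at time $t$ are $x=\zeta_\fm$, $y=y_0+[\zeta_\fk,\mu]$. Hence the linearized flow is
\begin{equation}\label{linear0}
x'=Ay,\qquad y'=-Cx .
\end{equation}
Restricting $x$ and $y$ to $\mu^\perp$ gives the system (\ref{linear}) for $H$.

\subsection{Spectra}

The {\it spectrum} of a function of $t\in\R$ with polynomial growth is the support of its Fourier transform, normalized so that $e^{i\lambda t}$ has spectrum $\{\lambda\}$. Suppose that uniformly bounded functions converge locally uniformly, and that their spectra eventually miss a given open interval. Then so does the spectrum of the limit. We will also use Bernstein's inequality: if $f$ is bounded with spectrum in $[-\sigma,\sigma]$, then $\sup|f'|\leq\sigma\sup|f|$.

\section{The general theme for the construction}

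In this section we state the condition on $\varphi$ and define the deformed metrics. Throughout, $W\in\fg$ satisfies $|W|<\frac12$.

\subsection{Nondegenerate vector fields}

A {\it datum} is a quadruple $(g,\mu,\nu,\eta)\in G\times\fm^3$ such that $\mu$ and $\eta$ are orthonormal, $[\nu,\eta]=0$ and $\ker\ad_\mu\subset\ker\ad_\nu$. In particular $[\nu,\mu]=0$. For $\sigma>0$ let $\fg_\sigma=\fk_\sigma+\fm_\sigma$ be the kernel of $\ad_\nu^2+\sigma^2$. On $\fg_\sigma$ the operator $\Lambda_\eta=\ad_\mu^{-1}\ad_\eta$ is defined. It preserves $\fk_\sigma$ and $\fm_\sigma$ and commutes with $\ad_\nu$. Given a vector field $\varphi$ and $n\in\fm_\sigma$, put
\begin{equation}\label{test}
f_{n,\eta}(t)=\langle R_n\varphi(g(t)),\eta\rangle-\langle R_{\Lambda_\eta n}\varphi(g(t)),\mu\rangle ,
\end{equation}
with $g(t)$ as in (\ref{flow}). We say that $\varphi$ is {\it degenerate} at the datum if, for all $\sigma>0$ and $n\in\fm_\sigma$, the spectrum of $f_{n,\eta}$ misses $(-\sigma,\sigma)$. We call $\varphi$ {\it nondegenerate} if it is degenerate at no datum with $\nu=\mu$. Finally, $\varphi$ is {\it finite} if its components are matrix coefficients of a finite dimensional representation of $G$. By the Peter--Weyl theorem, finite fields are $C^1$-dense.

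Theorem \ref{main} is the combination of the next two statements.

\begin{theorem}\label{part1}
If, for some $W$, there is a finite nondegenerate vector field on $M$, then $M$ admits a Finsler metric of positive flag curvature.
\end{theorem}

\begin{theorem}\label{part2}
If $c(M)+e(M)\leq1$, then for a suitable $W$ there is a finite nondegenerate vector field on $M$.
\end{theorem}

Both proofs use that degeneracy is a closed condition.

\begin{lemma}\label{closed}
Suppose that $\varphi_k\to\varphi$ in $C^1$, that $\varphi_k$ is degenerate at $(g_k,\mu_k,\nu_k,\eta_k)$, and that these data converge to a datum. Then $\varphi$ is degenerate at the limit.
\end{lemma}

\begin{proof}
Given $n\in\fm_\sigma$ for the limit, let $n_k$ be its projection to the sum of the eigenspaces of $-\ad_{\nu_k}^2$ whose eigenvalues tend to $\sigma^2$. Extend (\ref{test}) linearly to this sum. The functions $f_{n_k,\eta_k}$ are uniformly bounded and converge locally uniformly to $f_{n,\eta}$. Their spectra miss $(-\sigma+o(1),\sigma-o(1))$.
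\end{proof}

Until the end of Section 4 we fix $W$ and a finite nondegenerate field $\varphi$. By Lemma \ref{closed} and compactness there is $\varepsilon\in(0,\frac14)$ such that
\begin{equation}\label{eps}
\varphi\mbox{ is degenerate at no datum with }|\nu-\mu|<\varepsilon .
\end{equation}
Choose a finite dimensional space $\cE_1\subset C^\infty(G,\C)$ which contains $1$ and the components of $\varphi$, and is stable under left and right translations and complex conjugation. Let $\cE\supset\cE_1$ be spanned by the products of two elements of $\cE_1$. For $\nu\in\fm$ the formula
$$(D_\nu F)(g)=-i\,\tfrac{d}{dt}\big|_{t=0}F(\exp(tW)g\exp(t\nu))$$
defines a Hermitian operator on $\cE$. Its eigenvalues are the frequencies along the curves (\ref{flow}). Fix a maximal abelian subspace $\fa\subset\fm$. The operators $D_\nu$, $\nu\in\fa$, commute, and their joint eigenvalues are affine functions of $\nu$. Let $\mathcal L$ be the list of these functions and of the restricted roots, with multiplicities.

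\subsection{A norm adapted to the resonances}

We want to split functions into parts of positive and negative frequency, smoothly in $\mu$. For the Euclidean norm this fails where a frequency changes sign. The following norm avoids the difficulty.

\begin{lemma}\label{norm}
There is a $K$-invariant convex function $\Phi_0$ on $\fm$, positively homogeneous of degree one, whose gradient $\nu_0$ has the following properties:
\begin{description}
\item{\rm (1)} on the unit sphere, $\nu_0$ is Lipschitz and $|\nu_0(\mu)-\mu|<\varepsilon$;
\item{\rm (2)} for each $\ell\in\mathcal L$, the sets $\{\ell\circ\nu_0>0\}$ and $\{\ell\circ\nu_0<0\}$ have disjoint closures in $\fa\backslash0$.
\end{description}
\end{lemma}

\begin{proof}
Let $N(\nu)$ be the sum of the trace norms of $D_\nu$ and $\ad_\nu$. It is convex, Lipschitz and $K$-invariant, and it equals $\sum_{\ell\in\mathcal L}|\ell|$ on $\fa$. The nonempty intersections of the sets $\{\ell=0\}$ are finitely many affine subspaces of $\fa$. Choose $r$ with $|r-1|<\varepsilon/2$, different from all their distances to the origin. For small $\delta>0$ let $\Phi_0$ be the support function of the strictly convex body
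$$\mathcal B=\{\nu\in\fm:\ |\nu|^2+2\delta N(\nu)\leq r^2\}.$$
For $|\mu|=1$, the vector $\nu=\nu_0(\mu)$ maximizes $\langle\mu,\cdot\rangle$ on $\mathcal B$. So $s\mu\in\nu+\delta\,\partial N(\nu)$ for some $s>0$, where $\partial N$ is the subdifferential. Hence $s=r+O(\delta)$ and $\nu=r\mu+O(\delta)$. Moreover $s\langle\mu,\nu-\nu'\rangle\geq\frac12|\nu-\nu'|^2$ for all $\nu'\in\mathcal B$. Adding this inequality, divided by $s$, for two values of $\mu$ shows that $\nu_0$ is Lipschitz. This proves (1).

Suppose (2) fails for $\ell_0$. Then there are unit vectors $\mu_k^\pm\to\mu$ in $\fa$ with $\pm\ell_0(\nu_k^\pm)>0$, where $\nu_k^\pm=\nu_0(\mu_k^\pm)$. We may assume that the sign of each $\ell(\nu_k^\pm)$ is independent of $k$. Put $\nu=\nu_0(\mu)$. Passing to the limit in the multiplier rule on $\fa$, we get
\begin{equation}\label{multiplier}
s^\pm\mu=\nu+\delta\sum_{\ell}\sigma_\ell^\pm\nabla\ell ,
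\end{equation}
where $|\sigma^\pm_\ell|\leq1$, and $\sigma_\ell^\pm$ is the sign of $\ell(\nu_k^\pm)$ whenever this number is nonzero. If $\ell(\nu)\neq0$ then $\sigma_\ell^+=\sigma_\ell^-$. Thus $(s^+-s^-)\mu$ lies in $\mathcal U=\mathrm{span}\{\nabla\ell:\ell(\nu)=0\}$. If $\mu\in\mathcal U$, then the intersection $\nu+\mathcal U^\perp$ has distance $r+O(\delta)$ from the origin, which is impossible for small $\delta$. So $s^+=s^-$. Pairing the difference of the equations (\ref{multiplier}) with $\nu_k^+-\nu$ gives
$$0=\sum_{\ell(\nu)=0}(\sigma_\ell^+-\sigma_\ell^-)\,\ell(\nu_k^+).$$
Each term is nonnegative and the term of $\ell_0$ is positive. This is a contradiction.
\end{proof}

\subsection{Functions of positive frequency}

For $\cE'=\cE_1$ or $\cE$, let $\mathcal A(\cE')$ consist of the smooth complex functions $F$ on $T^*M\backslash0$, homogeneous of degree one, with $F(\cdot,\mu)\in\cE'$ for all $\mu$. We say that $F$ has {\it positive frequency} if each $F(\cdot,\mu)$ is a sum of eigenvectors of $D_{\nu_0(\mu)}$ with eigenvalues $\geq0$.

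\begin{lemma}\label{split}
Each real $F\in\mathcal A(\cE')$ can be written as $F_++\overline{F_+}$, where $F_+\in\mathcal A(\cE')$ has positive frequency.
\end{lemma}

\begin{proof}
Using a $K$-invariant partition of unity on the unit sphere of $\fm$, it suffices to work near the $K$-orbit of a unit vector $\mu_0\in\fa$. Let $\fg_0$ and $K_0$ be the centralizers of $\mu_0$ in $\fg$ and $K$. A small ball $\mathcal O$ around $\mu_0$ in $\fm\cap\fg_0$ is a slice, and each of its points is $K_0$-conjugate to a point of $\mathcal O\cap\fa$.

Let $\alpha$ be a restricted root with $\alpha(\mu_0)=0$. The function $\alpha\circ\nu_0$ is odd under the reflection in $\alpha$. By Lemma \ref{norm} (2) it therefore vanishes on $\mathcal O\cap\fa$, if $\mathcal O$ is small. So $\nu_0(\mathcal O\cap\fa)$ lies in the intersection $\fa_0$ of $\fa$ with the center of $\fg_0$. The centralizer of $\mu_0$ in $G$ is connected, so $K_0$ fixes $\fa_0$ pointwise. Hence $\nu_0(\mathcal O)=\nu_0(\mathcal O\cap\fa)\subset\fa_0$.

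Decompose $F=\sum F_\ell$ on $G\times\mathcal O$ according to the joint eigenspaces of the $D_\nu$, $\nu\in\fa_0$. These spaces are stable under right translation by $K_0$, and complex conjugation changes $\ell$ to $-\ell$. After shrinking $\mathcal O$, no $\ell\circ\nu_0$ takes both signs on $\mathcal O$. Put $F_+=\sum c_\ell F_\ell$, where $c_\ell$ is $1$, $0$ or $\frac12$ according as $\ell\circ\nu_0$ takes a positive value, takes a negative value, or vanishes on $\mathcal O$. This function is smooth and $K_0$-invariant, and its $K$-invariant extension has the required properties.
\end{proof}

\subsection{The deformed metrics}

Let $\hat\varphi(g,\mu)=\langle\varphi(g),\mu\rangle$. Denote by $L_F$ the Lie derivative along the Hamiltonian field of $F$, and put $\{F,F'\}=L_FF'$, so that $[L_F,L_{F'}]=L_{\{F,F'\}}$. By Lemma \ref{split} there are $a\in\mathcal A(\cE_1)$ and $b\in\mathcal A(\cE)$ of positive frequency with
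$$\hat\varphi=a+\bar a,\qquad -i\{a,\bar a\}=b+\bar b .$$
Define the real functions $u_1=i(a-\bar a)$ and $u_2=-i(b-\bar b)$. Let $\Psi_z$ be the time one map of the Hamiltonian $zu_1+z^2u_2$. It is a diffeomorphism of $T^*M\backslash0$ preserving $\vartheta_0$ and $\mathbf r$. The Campbell--Hausdorff formula gives, for Taylor series in $z$,
$$\Psi_z^*=\exp(L_{2iza-2iz^2b})\exp(L_{-iz\hat\varphi})\quad\mbox{mod } z^3 .$$
Since $\hat\varphi$ is linear on the fibres, $L_{\hat\varphi}$ preserves vertical vector fields. After complexification we therefore have
\begin{equation}\label{factor}
\Psi_z^*V=\exp(L_{2iza-2iz^2b})V\quad\mbox{mod } z^3 .
\end{equation}
For small $z$ the Lagrangian distribution $\Psi_z^*V$ is a graph $\{x=Sy\}$. Here $S=S(g,\mu,z)$ is smooth, real and symmetric, $S\mu=0$, and
$$S=zS_1+z^2S_2+O(z^3),\qquad S_1=-\mathrm{Hess}_\mu u_1 .$$

Next we smooth $\Phi_0$. For small $\kappa>0$, average it over $\mathrm{SO}(\fm)$ with a smooth, conjugation invariant probability density supported sufficiently near the identity, and add $\kappa|\mu|$. We obtain a $K$-invariant Minkowski norm $\Phi_\kappa$. For $|\mu|=1$ it satisfies
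\begin{equation}\label{bounds}
|\nabla\Phi_\kappa-\nu_0|\leq2\kappa,\qquad \kappa\leq A|_{\mu^\perp}\leq O(1).
\end{equation}
Here and in Section 4, the implied constants are independent of $\kappa$, $z$, $g$ and the unit vector $\mu$. Let $H_\kappa$ be the Hamiltonian (\ref{H}) for $\Phi_\kappa$. We will prove that
\begin{equation}\label{metric}
\tilde H_\kappa=H_\kappa\circ\Psi_z^{-1},\qquad z=\kappa^2,
\end{equation}
is the dual of a Finsler metric of positive flag curvature when $\kappa$ is small.

\section{The flag curvature of the deformed metrics}

In this section we prove Theorem \ref{part1}. Consider an orbit (\ref{flow}) of $H_\kappa$ with $|\mu|=1$, and regard $S$ as a function of $t$ along it. Choose an orthonormal basis $e_j$ of $\mu^\perp$ in which $A$, $\rho$, $\omega$, $C$ are diagonal, with entries $A_j$, $\rho_j$, $\omega_j$, $C_j$.

\subsection{The spectra of $S_1$ and $S_2$}

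\begin{lemma}\label{band}
The $(j,k)$-entries of $S_1$ and of $S_2-iS_1\rho S_1$ have spectrum in $[-\omega_j-\omega_k-O(\kappa),\infty)$. Consequently, for each fixed $m$, the $m$-th derivative of $(S_1)_{jk}$ is $O((\omega_j+\omega_k+\kappa)^m)$.
\end{lemma}

\begin{proof}
Let $\xi=[g,\mu]$ be the initial point. A local section of $G\to M$ extends the coordinates $(x,y)$ to the tangent spaces near $\xi$. Call a $t$-dependent germ at $\xi$ {\it admissible} if each of its derivatives at $\xi$ is a finite sum of terms $t^me^{i\lambda t}$ with $\lambda\geq-O(\kappa)$. This property is preserved by sums, derivatives, and products with a bounded number of factors.

First, $F\circ\Gamma_t$ is admissible if $F$ has positive frequency. Indeed, for each $\mu'$ the operator $D(\mu')=D_{\nabla\Phi_\kappa(\mu')}$ commutes with $D_{\nu_0(\mu')}$ and differs from it by $O(\kappa)$. So, for $\mu'$ near $\mu$,
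$$(F\circ\Gamma_t)(\cdot,\mu')=\frac1{2\pi i}\oint e^{i\lambda t}(\lambda-D(\mu'))^{-1}F(\cdot,\mu')\,d\lambda ,$$
where the fixed contour encloses only eigenvalues $\geq-O(\kappa)$ of $D(\mu)$. Now differentiate and take residues.

Second, we describe $\Gamma_t^*V$. By (\ref{linear0}) its equation is $\cos(t\omega)x+\omega^{-1}\sin(t\omega)Ay=0$. Let $\Pi(\mu')$ be the spectral projection of $-\ad_{\mu'}^2$ for the eigenvalues close to the nonzero eigenvalues of $-\ad_\mu^2$. It is smooth, and $\rho$ and $\omega$ are smooth and positive on its image. In the complex coordinates $x$ and $w=y+i\rho\Pi x$, we have $\Gamma_t^*V=\{x=N_tw\}$, where
$$N_t=\tfrac i2\rho^{-1}(e^{2it\omega}-1)\ \mbox{ on }\mathrm{im}\,\Pi,\qquad
N_t=-\omega^{-1}\tan(t\omega)A\ \mbox{ on }\ker\Pi .$$
On $\ker\Pi$ the smooth operator $\omega^2$ vanishes at $\xi$, so the derivatives of the second expression at $\xi$ are polynomials in $t$. Thus $N_t$ is admissible.

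By (\ref{factor}), $\Gamma_t^*\Psi_z^*V$ is obtained from $\Gamma_t^*V$, modulo $z^3$, by applying $\exp(L_{(2iza-2iz^2b)\circ\Gamma_t})$. Apply this operator to the frame of $\Gamma_t^*V$ whose matrix of $w$-components is the identity, and normalize the new frame in the same way. Only sums, products and derivatives of admissible germs occur. Hence, at $\xi$,
$$\Gamma_t^*\Psi_z^*V=\{x=(N_t+zN^1_t+z^2N^2_t)w\}\quad\mbox{mod } z^3,$$
where $N^1_t$ and $N^2_t$ have spectrum in $[-O(\kappa),\infty)$.

Along the orbit, (\ref{linear0}) reads $w'=i\omega w$ and $x'=Aw-i\omega x$. Therefore $w(t)=e^{it\omega}w(0)$ and $x(t)=e^{-it\omega}(x(0)-N_tw(0))$. So $\Psi_z^*V$ at $\Gamma_t\xi$ is the graph of $e^{-it\omega}(zN^1_t+z^2N^2_t)e^{-it\omega}$, modulo $z^3$. On the other hand, $x=Sy$ means that
$$x=S(1+i\rho S)^{-1}w=\big(zS_1+z^2(S_2-iS_1\rho S_1)+O(z^3)\big)w .$$
Comparing coefficients proves the first assertion. Since $S_1$ is real, its spectrum is symmetric, and the second assertion follows from Bernstein's inequality.
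\end{proof}

The low frequencies of $S_1$ are those of the functions (\ref{test}).

\begin{lemma}\label{low}
Let $(g,\mu,\nu,\eta)$ be a datum with $\nu=\nu_0(\mu)$. Then for some $\sigma>0$ and $e\in\fm_\sigma$, the trigonometric sum $\langle S_1(g(t),\mu)\eta,e\rangle$ has a frequency in $(-\sigma,\sigma)$.
\end{lemma}

\begin{proof}
The vectors $\mu+s\eta$ and $\nu$ lie in a common maximal abelian subspace, which also contains $\nu_s=\nu_0(\mu+s\eta)$. So $D_{\nu_s}$ commutes with $D_\nu$ and tends to it as $s\to0$. For small $s$, the function $a(\cdot,\mu+s\eta)$ therefore has no component with a negative eigenvalue of $D_\nu$. Thus both $P=a(\cdot,\mu)$ and $P=\partial_\eta a(\cdot,\mu)$ involve only eigenvalues $\geq0$ of $D_\nu$.

Fix $\sigma>0$ and put $J=\sigma^{-1}\ad_\nu$ on $\fg_\sigma$. For $\zeta\in\fk_\sigma$ let $\zeta_\pm=\frac12(\zeta\mp iJ\zeta)$. The operator $R_{\zeta_\pm}$ shifts the eigenvalues of $D_\nu$ by $\pm\sigma$. Write $\equiv$ for equality modulo eigenvectors with eigenvalues outside $(-\sigma,\sigma)$. Then $R_{\zeta_+}P\equiv0\equiv R_{\zeta_-}\bar P$, and so
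\begin{equation}\label{shift}
iR_\zeta(P-\bar P)\equiv iR_{\zeta_--\zeta_+}(P+\bar P)=-R_{J\zeta}(P+\bar P).
\end{equation}
By $K$-invariance, $\partial_{[\zeta,\mu]}u_1=R_\zeta u_1$. Differentiate this in the direction $\eta$, and use $[\zeta,\eta]=[\Lambda_\eta\zeta,\mu]$ and (\ref{shift}). With $n=J\zeta$ we get
$$\langle S_1\eta,[\zeta,\mu]\rangle=-R_\zeta\partial_\eta u_1+R_{\Lambda_\eta\zeta}u_1
\equiv\langle R_n\varphi,\eta\rangle-\langle R_{\Lambda_\eta n}\varphi,\mu\rangle .$$
Here $[\zeta,\mu]\in\fm_\sigma$, and $n$ ranges over $\fm_\sigma$. The lemma now follows from (\ref{eps}).
\end{proof}

\subsection{The key inequality}

Let $|\partial_t|$ be the operator which multiplies $e^{i\lambda t}$ by $|\lambda|$.

\begin{lemma}\label{beam}
Let $\sigma>0$, and let $Y$ be a real finite trigonometric sum with frequencies in $[-\sigma,\sigma]$. Put $U=Y''+\sigma^2Y$. Then the value at $t=0$ of
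$$\mathcal G_\sigma(Y)=\frac\sigma2|\partial_t|^3(Y^2)+\sigma^2(Y^2)''+\sigma^2YU-\frac34U^2-Y'U'-\frac{U'^2}{4\sigma^2}$$
is nonnegative. It is positive if $Y$ has a frequency in $(-\sigma,\sigma)$.
\end{lemma}

\begin{proof}
Rescaling $t$, we may assume $\sigma=1$. If $Y=\sum y_\lambda e^{i\lambda t}$, the value in question is $\sum y_\lambda\bar y_{\lambda'}k(\lambda,\lambda')$, where
$$k(\lambda,\lambda')=\tfrac12|\lambda-\lambda'|^3-(\lambda-\lambda')^2
+\tfrac12(2-\lambda^2-\lambda'^2)(1-\lambda\lambda')-\tfrac14(1-\lambda^2)(1-\lambda'^2)(3+\lambda\lambda').$$
This kernel is symmetric. For $|\lambda'|\leq1$, substitution shows that $k$ and $\partial_\lambda k$ vanish at $\lambda=\pm1$. All terms except the first have degree at most three in $\lambda$, so $\partial_\lambda^4k=6\delta_{\lambda'}$. Put $\beta(\lambda)=\sum\bar y_{\lambda'}k(\lambda,\lambda')$. Then $\beta''''=6\sum_{|\lambda'|<1}\bar y_{\lambda'}\delta_{\lambda'}$ on $(-1,1)$, and two integrations by parts give
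$$\int_{-1}^1|\beta''|^2d\lambda=6\sum y_\lambda\beta(\lambda)=6\,\mathcal G_1(Y)(0).$$
The integral vanishes only if $y_\lambda=0$ for all $|\lambda|<1$.
\end{proof}

\subsection{Proof of Theorem \ref{part1}}

The map $\Psi_z$ conjugates the flows of $H_\kappa$ and $\tilde H_\kappa$. We may therefore apply Lemma \ref{curv} to (\ref{linear0}) on $\mu^\perp\oplus\mu^\perp$, written in the coordinates $(x-Sy,y)$. The coefficients become
$$\tilde A=A-S'+SCS,\qquad\tilde B=SC,\qquad\tilde C=C .$$
The function $S(g,\mu,z)$ does not involve $\kappa$, and $g(t)$ has bounded derivatives. So its expansion in $z$ can be differentiated in $t$ with uniform remainders. Since $z=\kappa^2$, (\ref{bounds}) gives $\tilde A\geq(1-O(\kappa))A>0$. Thus $\tilde H_\kappa$ is the dual of a Finsler metric.

Let $\tilde Q$ be the matrix (\ref{Q}) of this system. We have $\cD\tilde A=zP_1+z^2P_2+O(z^3)$, where
\begin{align*}
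P_1&=-S_1''-S_1\omega^2-\omega^2S_1,\\
P_2&=-S_2''+2(S_1CS_1)'-S_2\omega^2-\omega^2S_2 .
\end{align*}
Hence, for each unit vector $\eta\in\mu^\perp$,
\begin{equation}\label{lower}
\langle\tilde Q\eta,\eta\rangle\geq E+z\langle Q_1\eta,\eta\rangle+z^2\langle Q_2\eta,\eta\rangle
-\tfrac34(1+O(\kappa))z^2\sum_j\frac{(P_1\eta)_j^2}{A_j}-O(z^3/\kappa).
\end{equation}
Here $E=\sum_jA_j\omega_j^2\eta_j^2$ and, with $P_0=S_1CS_1-S_2'$,
\begin{align*}
Q_1&=-\omega^2S_1'-S_1'\omega^2+\tfrac12P_1',\\
Q_2&=S_1'CS_1'+\omega^2P_0+P_0\omega^2+\tfrac12(P_2'-S_1CP_1-P_1CS_1).
\end{align*}

Suppose that, for a sequence $\kappa\to0$, there are $g$ and orthonormal $\mu,\eta$ with $\langle\tilde Q\eta,\eta\rangle\leq0$ at $t=0$. Pass to a subsequence along which $g$, $\mu$, $\eta$ and all $e_j$, $A_j$, $\rho_j$, $\omega_j$ converge. Call an index $j$ {\it slow} if $\omega_j\to0$, and {\it fast} otherwise. Split $\eta=\eta_s+\eta_f$ accordingly. We will repeatedly use that $\omega_j+\kappa=O(A_j)$. In particular, $A_j$ is bounded away from zero for fast $j$, and $|\eta_f|=O(\sqrt E)$.

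By Lemma \ref{band},
$$(P_1)_{jk}=O((\omega_j+\omega_k+\kappa)^2),\qquad(Q_1)_{jk}=O((\omega_j+\omega_k+\kappa)^3).$$
Since $\omega_k^{3/2}|\eta_k|=O(\sqrt E)$ and $\kappa^3=o(z)$, we get
\begin{equation}\label{slow1}
z\langle Q_1\eta_s,\eta_s\rangle=o(z\sqrt E)+o(z^2).
\end{equation}
Similarly $(P_1\eta)_j=O((\omega_j+\kappa)^2+\sqrt E)$. So, for slow $j$,
\begin{equation}\label{slow2}
z^2(P_1\eta)_j^2/A_j=O\big(z^2(\omega_j+\kappa)^3+z^2E/\kappa\big)=o(z^2)+o(E).
\end{equation}
Now (\ref{lower}) yields $0\geq(1-o(1))E-O(z\sqrt E)-O(z^2)$, so that $E=O(z^2)$. We may thus assume that $\eta_j/z$ has a limit $\chi_j$ for each fast $j$.

From now on all symbols denote the limits. Then $\nu=\nu_0(\mu)$ and $\omega\eta=0$, so $(g,\mu,\nu,\eta)$ is a datum. Also $C_j=0$ for slow $j$. Along the limit curve $g(t)$ put
$$Y_j=\langle S_1\eta,e_j\rangle,\qquad U_j=Y_j''+\omega_j^2Y_j,\qquad\tau=\langle S_2\eta,\eta\rangle .$$
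Divide (\ref{lower}) by $z^2$, discard the slow terms of $E$, and use (\ref{slow1}) and (\ref{slow2}). In the limit we obtain, at $t=0$,
\begin{equation}\label{limit}
0\geq-\tfrac12\tau'''+\sum_{j\ \mathrm{fast}}\Big(A_j\omega_j^2\chi_j^2-\chi_j(2\omega_j^2Y_j'+U_j')
+C_j\big(Y_j'^2+(Y_j^2)''+Y_jU_j\big)-\frac{3U_j^2}{4A_j}\Big).
\end{equation}

Each $Y_j$ is a finite trigonometric sum, because $u_1\in\mathcal A(\cE_1)$. By Lemma \ref{band} its frequencies lie in $[-\omega_j,\omega_j]$, so it is constant for slow $j$. The same lemma shows that $\tau-i\sum_j\rho_jY_j^2$ has spectrum in $[0,\infty)$. Since $\tau$ is real and bounded, this determines $\tau$ up to a constant. Namely, if $\sum_j\rho_jY_j^2=\sum p_\lambda e^{i\lambda t}$, then $\tau=\mathrm{const}-i\sum\mathrm{sgn}(\lambda)p_\lambda e^{i\lambda t}$. Therefore
$$-\tau'''=\sum_{j\ \mathrm{fast}}\rho_j|\partial_t|^3(Y_j^2).$$
Insert this in (\ref{limit}), use $\rho_j=\omega_j/A_j$ and $C_j=\omega_j^2/A_j$, and minimize over the $\chi_j$. The result is
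$$0\geq\sum_{j\ \mathrm{fast}}A_j^{-1}\mathcal G_{\omega_j}(Y_j)(0).$$
By Lemma \ref{beam}, no $Y_j$ has a frequency in $(-\omega_j,\omega_j)$. This contradicts Lemma \ref{low}. Hence $\tilde Q>0$ everywhere for small $\kappa$, and Theorem \ref{part1} is proved.

\section{Case I: the short closed geodesics}

We now begin the proof of Theorem \ref{part2}, so we assume $c(M)+e(M)\leq1$. From here on all data have $\nu=\mu$. The curves (\ref{flow}) are then the orbits of Katok's Hamiltonian $|\mu|+\langle\Ad_g\mu,W\rangle$.

Choose $\sigma_0>0$ such that, for each unit $\mu$, there is $\sigma>\sigma_0$ with $\fm_\sigma\neq0$. Put
$$d_0=3\dim G+1,\qquad L_0=\pi(d_0+1)/\sigma_0 .$$
We regard roots and characters of a torus as real linear forms, and write $(\exp X)^\chi=e^{i\chi(X)}$. Fix $W$ in the Lie algebra of a maximal torus $T_0$, with $|W|<\frac12$, such that
\begin{equation}\label{W}
\mbox{the numbers }\beta(W),\ \beta\mbox{ a root, are distinct and satisfy }L_0|\beta(W)|<\pi/2 .
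\end{equation}
The data fall into two cases.
\begin{description}
\item{\bf Case I.} The orbit of $[g,\mu]$ is closed, with least period $L\leq L_0$.
\item{\bf Case II.} The orbit is not closed, or its least period exceeds $L_0$.
\end{description}
For any closed orbit there is $h\in K$ fixing $\mu$ with $g(t+L)=g(t)h$, and hence
\begin{equation}\label{period}
f_{n,\eta}(t+L)=f_{\Ad_hn,\Ad_h\eta}(t).
\end{equation}
This section is devoted to the following statement.

\begin{proposition}\label{short}
The data of Case I form a compact set, and there is a smooth vector field which is degenerate at none of them.
\end{proposition}

\subsection{The reduction to finitely many tori}

Consider an orbit of Case I. Put $T=g^{-1}T_0g$, with Lie algebra $\ft$, and $W'=\Ad_g^{-1}W$. The element $\exp(LW')=h\exp(-L\mu)$ is regular by (\ref{W}), and it fixes $\mu$. So $\mu\in\ft$, and $h$ belongs to $T_K=T\cap K$. The regular element $\theta(\exp(LW'))=h\exp(L\mu)$ also lies in $T$, so $\theta\ft=\ft$.

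There are finitely many $K$-conjugacy classes of $\theta$-stable Cartan subalgebras \cite[Section VI.6]{Kn}. Hence $g$ lies in one of finitely many double cosets $T_0gK$. They give finitely many disjoint tori $gTK/K$ in $M$. The functions (\ref{test}) depend only on the $1$-jet of $\varphi$ along the geodesic, so we can treat one torus at a time. We fix $g$ accordingly.

Put $\fb=\ft\cap\fm$. Then $T/T_K$ is the quotient of $\fb$ by the lattice
$$\mathbf L=\{v\in\fb:\exp v\in K\}=\{v\in\fb:\exp2v=1\}=\fb\cap\pi Q^\vee ,$$
where $Q^\vee$ is the coroot lattice. The last equality uses that $G$ is simply connected. The vector $v=L(\mu+W'_\fm)$ is primitive in $\mathbf L$, because $L$ is the least period. It has length at most $2L_0$, and it determines $L=L_v$ and $\mu=\mu_v$. Up to the action of $K$, the orbits of Case I over our torus are thus the orbits of the points $[g\tau,\mu_v]$, where $\tau\in T$ and $v$ lies in a finite set $\cV\subset\mathbf L$. This proves the compactness in Proposition \ref{short}. The corresponding curves in $G$ are
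$$g(t)=g\tau\exp(t(W'+\mu_v)).$$

We record two facts about $v\in\cV$.
\begin{description}
\item{\rm (F1)} A character $\chi$ of $T$ has the frequency $\chi(W'+\mu_v)$ along these curves. This is $\chi(v)/L_v$ if $\chi$ vanishes on $\ft\cap\fk$. Since $v$ is primitive, the frequencies of the characters with a prescribed restriction to $T_K$ fill a coset of $(2\pi/L_v)\Z$.
\item{\rm (F2)} Some root $\alpha$ satisfies $\alpha(v)\geq2\pi$, since a nonzero element of $Q^\vee$ is not minuscule. For such a root, $\alpha(W'_\fm)=\frac12(\alpha-\theta\alpha)(W')$ is nonzero and less than $\pi/(2L_0)$ in absolute value.
\end{description}

Suppose a root $\beta$ vanishes on $\mu_v$. Then so does $\theta\beta$, and $h^\beta=h^{\theta\beta}$ together with (\ref{W}) forces $\theta\beta=\beta$. So the centralizer of $\mu_v$ in $\fm$ is $\fb+\fq$ for every $v\in\cV$, where $\fq$ is the sum of the root planes contained in $\fm$. Denote its orthogonal complement in $\fm$ by $\fm'$. The space $\fq_\C$ has a basis of root vectors $E_\beta$. The space $\fm'_\C$ has a basis of vectors $n_\alpha$, proportional to $E_\alpha-\theta E_\alpha$ and indexed by the pairs $\{\alpha,\theta\alpha\}$ with $\theta\alpha\neq\alpha$. We have
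$$-\ad_\mu^2n_\alpha=\alpha(\mu)^2n_\alpha\quad(\mu\in\fb),\qquad\Ad_sn_\alpha=s^\alpha n_\alpha\quad(s\in T_K).$$
The dual bases are denoted by $E_\beta^*$ and $n_\alpha^*$. If $\alpha$ is {\it real}, i.e.\ $\theta\alpha=-\alpha$, we take $n_\alpha$ real. In this case $s^\alpha=\pm1$ on $T_K$.

Let $\Theta_\tau$, $\tau\in T$, be a smooth family of real bilinear forms on $\fm'\times(\fb+\fq)$ such that
\begin{equation}\label{equiv}
\Theta_{\tau s}(n,\eta)=\Theta_\tau(\Ad_sn,\Ad_s\eta),\qquad s\in T_K .
\end{equation}
Since $\fm'$ is normal to the torus, there is a field $\varphi$ which vanishes on the torus, is supported near it, and satisfies $\langle R_n\varphi(g\tau),\eta\rangle=\Theta_\tau(n,\eta)$. Then
$$f_{n,\eta}=\Theta(n,\eta)-\Theta(\Lambda_\eta n,\mu_v),$$
which we extend complex bilinearly to all $\eta\in(\fb+\fq)_\C$. For $\eta\in\fb$ this gives
\begin{equation}\label{fb}
f_{n_\alpha,\eta}=\Theta(n_\alpha,\pi^v_\alpha\eta),\qquad\pi_\alpha^v\eta=\eta-\frac{\alpha(\eta)}{\alpha(\mu_v)}\mu_v .
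\end{equation}
Note that $\pi_\alpha^v$ induces an injective map on $\fb/\R\mu_v$.

For a given orbit, consider the space of those $\eta$ for which every $f_{n_\alpha,\eta}$ has spectrum outside $(-|\alpha(\mu_v)|,|\alpha(\mu_v)|)$. It is $\Ad_h$-stable by (\ref{period}). Now $\Ad_h$ is trivial on $\fb$, and its eigenvalues $e^{iL\beta(W')}$ on the $E_\beta\in\fq_\C$ are distinct and different from $1$. So it suffices to find $\Theta$ with the following properties, for all $v\in\cV$ and $\tau\in T$:
\begin{description}
\item{\rm (A)} for each nonzero $\eta\in\fb/\R\mu_v$, some $f_{n_\alpha,\eta}$ has a frequency $\lambda$ with $|\lambda|<|\alpha(\mu_v)|$;
\item{\rm (B)} the same holds for each root vector $\eta=E_\beta\in\fq_\C$.
\end{description}

\subsection{The real roots}

Let $\Delta$ be the system of real roots, with irreducible components $\Delta_i$ of ranks $l_i$. Let $r_i$ be the multiplicity of $-1$ as an eigenvalue of the longest Weyl group element of $\Delta_i$.

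\begin{lemma}\label{roots}
The following statements hold.
\begin{description}
\item{\rm (1)} $\dim\fb=c(M)+\sum r_i$. In particular $\sum(l_i-r_i)\leq c(M)$.
\item{\rm (2)} The functions $\alpha\mapsto s^\alpha$ on $\Delta$, for $s\in T_K$, are exactly the functions $(-1)^{\alpha(q)}$, for $q$ in the coroot lattice $Q_\Delta^\vee$ of $\Delta$.
\item{\rm (3)} At most $e(M)$ components have type $A_2$ or $B_3$.
\end{description}
\end{lemma}

\begin{proof}
Choose positive roots so that a generic element of $\ft\cap\fk$ is dominant. Then $\Delta$ is generated by simple roots. If $w_0$ is the longest element for $\Delta$, then $w_0\theta$ preserves the positive roots. So it is the diagram automorphism in the outer class of $\theta$, and its fixed space has dimension $\rk K$. This fixed space is the sum of $\ft\cap\fk$ and the $(-1)$-eigenspace of $w_0$. Together with $\sum l_i\leq\dim\fb$, this proves (1).

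We have $T_K=\exp(\ft\cap\fk)\exp\mathbf L$ and $\pi Q^\vee_\Delta\subset\mathbf L$. On $Q^\vee/Q_\Delta^\vee$ the involution $\theta$ acts as $w_0\theta$, and so it permutes a basis. Hence each element of $\fb\cap Q^\vee$ has the form $q+(1-\theta)q'$ with $q\in Q_\Delta^\vee$ and $q'\in Q^\vee$. A real root $\alpha$ takes the even value $2\alpha(q')$ on the second summand. This proves (2).

For (3) we may assume that $M$ is irreducible. A component $B_3$ is a subdiagram of the Dynkin diagram of $\fg$, and it forces $M$ to have rank at least three. Since $c(M)\leq1$, the algebra $\fg$ is then $B_k$ or $F_4$, the space $M$ occurs in (\ref{list}), and there is only one such component. By (1), a component $A_2$ requires $c(M)=1$ and is unique. The irreducible spaces of corank one are $\mathrm{SU}(3)/\mathrm{SO}(3)$ and the Grassmannians $\mathrm{SO}(2p+2q+2)/\mathrm{SO}(2p+1)\mathrm{SO}(2q+1)$. For the latter, $\theta$ acts on the standard coordinates of $\ft$ by a signed permutation. So $\Delta$ is a sum of at most one $D_l$ and copies of $A_1$, and $A_2$ does not occur.
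\end{proof}

We count $A_1=C_1$ and $B_2=C_2$ among the components of type $C$. Let $\Delta_C$ be the set of long positive roots in these components, and let $\Delta_*$ be the set of positive roots in the other components. By Lemma \ref{roots} (2), the roots in $\Delta_C$ are trivial on $T_K$, and those in $\Delta_*$ are not. Put
$$d=\max\{0,\ \dim\fb-1-|\Delta_C|\}.$$

\begin{lemma}\label{sections}
Let $v\in\cV$ and $N_0>0$. There are pointwise linearly independent maps $y^1,\ldots,y^d:T\to\R^{\Delta_*}$ such that $y^m_\alpha(\tau s)=s^\alpha y^m_\alpha(\tau)$ for $s\in T_K$, and each $y_\alpha^m$ is a finite linear combination of characters $\chi$ with
$$\chi(v)=0,\qquad|\chi(v')|>N_0\ \mbox{ for all }v'\in\cV\backslash\{\pm v\}.$$
\end{lemma}

\begin{proof}
Consider a component $\Delta_i$ not of type $C$, and write $l=l_i$. Let $\Sigma$ be the set of its positive roots with $\alpha(v)\in2\pi\Z$. By Lemma \ref{roots} (2), these are the positive roots which are even on some $q$ in the coroot lattice of $\Delta_i$. Choose $\alpha_1,\ldots,\alpha_k\in\Sigma$ whose restrictions to $T_K$ form a basis of the $\Z/2$-vector space generated by $\Sigma|_{T_K}$. Here $k\leq l$. Expanding in this basis, each $\alpha\in\Sigma$ defines a nontrivial character of $\{\pm1\}^k$, and thus a real line bundle $\Xi_\alpha$ over the torus $\mathrm U(1)^k/\{\pm1\}^k$.

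We count pointwise independent sections of $\bigoplus_{\alpha\in\Sigma}\Xi_\alpha$ in two ways. By general position there are at least $|\Sigma|-l$. On the other hand, if two roots are congruent modulo twice the weight lattice, their line bundles coincide. The sum of these two bundles is trivial, since $\Xi_\alpha\otimes\C$ is trivialized by a monomial. We call two such roots a {\it pair}. As $l-r_i\leq1$, the following subcases are exhaustive.

{\bf Subcase 1.}\quad $D_l$ with $l\geq3$ (including $A_3$), or $B_l$ with $l$ even.

In standard coordinates, $q$ is an integer vector with even sum. So there are $[l/2]$ disjoint sets $\{j,j'\}$ with $q_j\equiv q_{j'}$ mod $2$. Each gives the pair $e_j\pm e_{j'}$ in $\Sigma$. We get $2[l/2]=r_i$ sections.

{\bf Subcase 2.}\quad $G_2$.

The weight and root lattices agree, and each of the three nonzero classes modulo $2$ contains two positive roots. One of the classes is even on $q$. We get $2=r_i$ sections.

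{\bf Subcase 3.}\quad $B_l$ with $l\geq5$, $F_4$, $E_7$ or $E_8$.

The number $l+2|\Sigma|$ is the dimension of the fixed algebra of $\Ad(\exp\pi q)$ in the compact Lie algebra of type $\Delta_i$. An automorphism of order at most two has trace at least $-l$. So $l+2|\Sigma|$ is at least the number of positive roots, which here is at least $5l$. We get $|\Sigma|-l\geq l=r_i$ sections.

{\bf Subcase 4.}\quad $A_2$ or $B_3$.

We get $r_i-1$ sections. For $A_2$ this number is zero, and for $B_3$ the argument of Subcase 1 gives one pair.

A component of type $C$ contributes $r_i$ roots to $\Delta_C$. By Lemma \ref{roots}, the total number of sections is therefore at least
\begin{equation}\label{count}
\dim\fb-c(M)-e(M)-|\Delta_C|\geq\dim\fb-1-|\Delta_C| .
\end{equation}

It remains to transfer the sections to $T$. We approximate their components by real trigonometric polynomials on $\mathrm U(1)^k$ with the same equivariance. These have no constant terms, since the characters of $\{\pm1\}^k$ are nontrivial. As $v$ is primitive, there are characters $\chi_j$ of $T$ which agree with $\alpha_j$ on $T_K$ and vanish on $v$. Choose a character $\gamma$ of $T/T_K$ vanishing on $v$ and on no element of $\cV\backslash\{\pm v\}$. Pull the polynomials back by the homomorphism $T\to\mathrm U(1)^k$ with components $\chi_j+N^j\gamma$. If the integer $N$ is large, each of the finitely many monomials becomes a character as in the lemma. We extend these maps by zero to the other roots of $\Delta_*$.
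\end{proof}

\subsection{Proof of Proposition \ref{short}}

We construct $\Theta$ as a sum of terms satisfying (\ref{equiv}). Steps 1--3 define it on $\fm'\times\fb$ and give (A). Step 4 defines it on $\fm'\times\fq$ and gives (B).

{\bf Step 1.}\quad Start with the constant form $\sum_{\alpha\in\Delta_C}n_\alpha^*\otimes\zeta_\alpha$, where $\zeta_\alpha\in\fb^*$. By (\ref{fb}), $f_{n_\alpha,\eta}$ is the constant $\zeta_\alpha(\pi_\alpha^v\eta)$, and this can be any linear function of $\eta\in\fb/\R\mu_v$. For a generic choice of the $\zeta_\alpha$, the common kernel $\mathcal K_v\subset\fb/\R\mu_v$ of these functions has dimension $d$ for all $v\in\cV$. If $d=0$, then (A) holds and we go to Step 4.

{\bf Step 2.}\quad We select one vector from each set $\cV\cap\{\pm v\}$. If both signs occur, take a root $\alpha$ as in (F2). Since
$$L_{\pm v}\,\alpha(\mu_{\pm v})=\pm\alpha(v)-L_{\pm v}\,\alpha(W'_\fm),$$
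one of these two numbers exceeds $2\pi$ in absolute value. We name the two vectors so that
\begin{equation}\label{long}
L_{-v}|\alpha(\mu_{-v})|>2\pi ,
\end{equation}
select $v$, and denote this root by $\alpha_v$.

For each selected $v$ choose $\zeta_1,\ldots,\zeta_d\in\fb^*$ which vanish on $\mu_v$ and form a basis of $\mathcal K_v^*$. If $-v\in\cV$, we also require that $\zeta_1,\ldots,\zeta_{d-1}$ vanish on $\mu_{-v}$ and cut out a line $\mathcal K'_{-v}$ in $\mathcal K_{-v}$. This is possible because the annihilator of $\{\mu_v,\mu_{-v}\}$ restricts to a subspace of codimension at most one in each $\mathcal K_{\pm v}^*$. With the maps of Lemma \ref{sections} for $v$, add to $\Theta$ the term
$$\sum_{\alpha\in\Delta_*}\sum_{m=1}^dy_\alpha^m\,n_\alpha^*\otimes\zeta_m .$$
By (F1), it is constant along the orbits belonging to $\pm v$. If $N_0$ is large, its frequencies along the orbits belonging to any other $v'$ exceed all $|\alpha(\mu_{v'})|$ in absolute value. So the terms for different selected vectors do not interfere.

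Suppose that all $f_{n_\alpha,\eta}$ with $\alpha\in\Delta_C\cup\Delta_*$ have mean value zero. For an orbit belonging to $v$, this says that $\eta\in\mathcal K_v$ and $\sum_m\zeta_m(\eta)y^m(\tau)=0$. Hence $\eta=0$, and (A) holds. For an orbit belonging to $-v$ and $|\eta|=1$, it implies that $\eta$ lies within $O(|\zeta_d|)$ of the line $\mathcal K'_{-v}$.

Choose one covector $\zeta\in\fb^*$ such that $\zeta\circ\pi_{\alpha_v}^{-v}$ is nonzero on $\mathcal K'_{-v}$ for all these lines. Then scale down each $\zeta_d$. We arrive at the following statement for the orbits belonging to $-v$:
\begin{equation}\label{rest}
\mbox{if the above mean values and }\zeta(\pi_{\alpha_v}^{-v}\eta)\mbox{ vanish, then }\eta=0 .
\end{equation}

{\bf Step 3.}\quad Let $v$ be selected, with $-v\in\cV$. By (\ref{long}) and (F1), there is a character $\chi_v$ agreeing with $\alpha_v$ on $T_K$ whose frequency $\lambda_v$ along the orbits of $-v$ satisfies $0<|\lambda_v|<|\alpha_v(\mu_{-v})|$. Add to $\Theta$ the terms $c_v\tau^{\chi_v}n_{\alpha_v}^*\otimes\zeta$ and their complex conjugates. Here the numbers $c_v>0$ are small, and in some ordering each is much smaller than the preceding one.

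The two conclusions of Step 2 assert the injectivity of compact families of linear maps, so they persist. Along an orbit of $-v$, the coefficient of $f_{n_{\alpha_v},\eta}$ at the frequency $\lambda_v$ comes only from the new terms. It is $\zeta(\pi_{\alpha_v}^{-v}\eta)$ times a nonempty sum of functions of $\tau$, each of which has constant nonzero modulus proportional to some $c_{v'}$. No $c_{v'}$ occurs twice. Indeed, a term and its conjugate involve the same $n_\alpha^*$ only for real $\alpha$, and their frequencies are opposite, while $\lambda_v\neq0$. So the largest summand dominates, and the sum has no zero. Together with (\ref{rest}), this gives (A) for $-v$.

{\bf Step 4.}\quad Choose one root $\beta$ for each root plane in $\fq$. For each $v\in\cV$ take $\alpha$ as in (F2), so that $L_v|\alpha(\mu_v)|>\pi$. By (F1), some character $\chi$ agreeing with $\alpha+\beta$ on $T_K$ has a frequency $\lambda$ with $|\lambda|\leq\pi/L_v<|\alpha(\mu_v)|$. Add to $\Theta$ the terms $c_{v,\beta}\tau^\chi n_\alpha^*\otimes E_\beta^*$ and their conjugates. By (\ref{fb}), this does not affect (A).

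Along an orbit of $v$, the coefficient of $f_{n_\alpha,E_\beta}$ at the frequency $\lambda$ is a nonempty sum of the kind met in Step 3, plus a contribution of $\Theta(\Lambda_{E_\beta}n_\alpha,\mu_v)$. The latter is bounded independently of the numbers $c_{v,\beta}$. If these numbers are large and of very different sizes, the coefficient has no zero. The case of $E_{-\beta}$ follows by conjugation. This proves (B), and with it Proposition \ref{short}.

\section{Case II: the remaining geodesics and summary}

\subsection{Independent conditions}

In Case II, degeneracy imposes so many conditions on $\varphi$ that a dimension count applies. Let $\mathcal S$ be the space of functions $\psi(t)$ whose Fourier transform $\hat\psi$ is smooth with compact support in $(-\sigma_0,\sigma_0)$.

\begin{lemma}\label{rank}
Consider a datum of Case II and a nonzero $n\in\fm_\sigma$ with $\sigma>\sigma_0$. Then there are real $\psi_1,\ldots,\psi_{d_0}\in\mathcal S$ such that the functionals $\varphi\mapsto\int f_{n,\eta}\psi_j\,dt$ are linearly independent.
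\end{lemma}

\begin{proof}
Since $\mathcal S$ is spanned by real functions, it suffices to show that the $\psi\in\mathcal S$ giving the zero functional form a subspace of codimension at least $d_0$. Let $\psi$ be such a function.

The geodesic $\gamma(t)=g(t)K$ is real analytic. In the frame $g(t)$ its velocity is transversal to $\mu^\perp$, because $|W|<1$. Let $I$ be a short closed interval and let $\mathcal Z$ be the group of periods, i.e.\ $0$ or $L\Z$. We claim that $\gamma(t)\in\gamma(I)$ for only countably many $t\notin I+\mathcal Z$. Otherwise, by analyticity, two arcs of $\gamma$ coincide without differing by a period. A geodesic is determined by its initial direction, so the arcs have opposite orientations. With Riemannian arc length as parameter we then have $\gamma(s)=\gamma(s_0-s)$ for all $s$. This is impossible, since the velocity at $s_0/2$ is nonzero.

Use the coordinates $(t,x)\mapsto g(t)\exp(x)K$, $x\in\mu^\perp$, near $\gamma(I)$. Let $\Theta(t)\in\mathrm{End}(\mu^\perp)$ be smooth and supported in the interior of $I$, and let $\chi$ be a cutoff function on $\mu^\perp$ equal to $1$ near $0$. Define $\varphi_\delta(g(t)\exp x)=\chi(x/\delta)\Theta(t)x$, and extend it by zero. As $\delta\to0$, the derivatives of $\varphi_\delta$ stay bounded and tend to zero off $\gamma(I)$. For $t\in I$ the second term of (\ref{test}) vanishes. Dominated convergence and (\ref{period}) give
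$$\int_I\sum_k\psi(t+kL)\langle\Theta(t)\Ad_h^kn,\Ad_h^k\eta\rangle\,dt=0,$$
where only $k=0$ occurs if the orbit is not closed. In that case $\psi$ vanishes on $I$, and so $\psi=0$ by analyticity.

If the orbit is closed, choose an eigenvalue $e^{i\vartheta}$ of $\Ad_h\otimes\Ad_h$ for which $n\otimes\eta$ has a nonzero component. Since $\Theta$ is arbitrary, $\sum_ke^{ik\vartheta}\psi(t+kL)=0$ on $I$. By Poisson summation this is a finite trigonometric sum, whose coefficients are proportional to the values of $\hat\psi$ on a coset of $(2\pi/L)\Z$. So these values vanish. The coset has at least $\sigma_0L/\pi-1\geq d_0$ points in $(-\sigma_0,\sigma_0)$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{part2}}

By Proposition \ref{short}, Lemma \ref{closed} and density, there is a finite field $\varphi_0$ which is degenerate at no datum of Case I. The data with $\nu=\mu$ at which it is degenerate form a compact set $\mathcal C$.

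Fix a point of $\mathcal C$, and choose $n\in\fm_\sigma$ and $\psi_1,\ldots,\psi_{d_0}$ as in Lemma \ref{rank}. For $(g',\mu',\eta')\in G\times\fm\times\fm$ near this point, let $\Pi'$ be the spectral projection of $-\ad_{\mu'}^2$ for the eigenvalues near $\sigma^2$. Define $f$ by (\ref{test}) for the primed quantities, with $\Pi'n$ in place of $n$ and $\ad_{\mu'}^{-1}\Pi'\ad_{\eta'}$ in place of $\Lambda_\eta$. The integrals $\int f\psi_j\,dt$ are linear in $\varphi$. They are smooth in $(g',\mu',\eta')$, since the derivatives of $f$ grow polynomially in $t$. They all vanish at any nearby datum where $\varphi$ is degenerate.

By compactness and density, there are finitely many such neighborhoods $\mathcal O_i$ covering $\mathcal C$, and a finite dimensional space $\mathcal P$ of finite fields, such that the $d_0$ functionals are independent on $\mathcal P$ at each point of each $\mathcal O_i$. Their common zeros in $\mathcal O_i\times(\varphi_0+\mathcal P)$ form a manifold of dimension at most
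$$3\dim G+\dim\mathcal P-d_0<\dim\mathcal P .$$
Its projection to $\varphi_0+\mathcal P$ has measure zero. Choose $\varphi\in\varphi_0+\mathcal P$ outside these finitely many projections and close to $\varphi_0$. By Lemma \ref{closed}, each datum with $\nu=\mu$ at which $\varphi$ is degenerate lies in some $\mathcal O_i$. So there is no such datum, and $\varphi$ is nondegenerate. This proves Theorem \ref{part2}. Together with Theorem \ref{part1}, it completes the proof of Theorem \ref{main}.

\subsection{Remarks on the remaining spaces}\label{remarks}

Theorem \ref{part1} and the arguments of this section hold for every compact simply connected symmetric space. The hypothesis $c(M)+e(M)\leq1$ serves only to obtain condition (A), through the count (\ref{count}). For the other symmetric spaces, the method reduces the existence of a positively curved Finsler metric to finding forms $\Theta$ with property (A) on finitely many flat tori. We do not claim that such forms always exist, since the flow of (\ref{metric}) is conjugate to that of $H_\kappa$ and keeps all its families of closed geodesics. Products of many three-spheres and compact Lie groups of large rank are natural next cases of Problem \ref{problem}. We also leave open whether the metrics in Theorem \ref{main} can be chosen reversible.

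\end{document}
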